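# Anomalous dissipation in stochastic second grade fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** The statistical theory of two-dimensional turbulence assumes that a randomly stirred fluid with large-scale drag loses enstrophy to viscosity at a rate that stays positive as the viscosity vanishes. We prove this for second grade fluids on the torus. The drag has any order strictly between 0 and 2, and the force is a white noise of small amplitude on finitely many Fourier modes. Neither depends on the viscosity. We assume that two of the forced wave vectors are non-parallel and of different lengths, and this condition is necessary. For every stationary solution we also obtain the cumulative form of the $k^{-7}$ energy spectrum and Yaglom's flux law. The inviscid limits are dissipative stationary solutions of critical regularity.

## 1. Introduction

This paper concerns the statistically steady motion of a second grade fluid at small viscosity. The Cauchy stress of such a fluid is
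$$\mathbb T=-\pi\mathbb I+\nu\mathbb A_1+\alpha(\mathbb A_2-\mathbb A_1^2),$$
where $\mathbb A_1,\mathbb A_2$ are the first two Rivlin–Ericksen tensors of the velocity $Y$, $\nu$ is the viscosity and $\alpha>0$ is a material modulus [13]. Put $\upsilon(Y)=Y-\alpha\Delta Y$. In two dimensions the inviscid flow transports $\operatorname{curl}\upsilon(Y)$, and half the square of its $L^2$ norm plays the role of the enstrophy.

According to Kraichnan [19] and Batchelor [2], enstrophy injected at large scales travels with constant flux to small scales, where any positive viscosity destroys it. Energy stays at large scales, so a drag is needed to keep it bounded as $\nu\to0$. We therefore study the system
$$d\upsilon(Y)=\big(\nu\Delta Y-\mathcal RY-\operatorname{curl}\upsilon(Y)\times Y-\nabla\pi\big)dt+\varepsilon\sum_{k\in\mathcal K}G^k\,dW^k_t,\qquad \operatorname{div}Y=0\tag{1.1}$$
on the torus. The $G^k$ are finitely many Fourier modes, and the drag $\mathcal R$ is a positive Fourier multiplier of order $\vartheta\in(0,2)$. The basic example is a film floating on a viscous layer of depth $h$ (cf. [24]), for which the symbol of $\mathcal R$ is a multiple of $|\xi|\coth(h|\xi|)$. The question is whether the drag absorbs all the injected enstrophy as $\nu\to0$, or whether a fixed part is left to the viscosity. The second alternative is called anomalous dissipation.

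The well-posedness of two-dimensional second grade fluids in $H^3$ goes back to [11]. The stochastic case was treated in [23] for the Dirichlet condition, and by Chemetov and Cipriano [10] for the Navier condition. Both works rely on the $L^2$ estimate for $\operatorname{curl}\upsilon(Y)$. Mixing at fixed viscosity is studied in [25]. These results do not describe the stationary state as $\nu\to0$. For the Navier–Stokes-$\alpha$ model, which has the same nonlinearity, dimensional analysis allows several spectra, and the simulations in [21] select $k^{-7}$.

For the two-dimensional Navier–Stokes equations with Rayleigh friction there is no anomalous dissipation [12], [7]. With a drag that weakens at small scales, Bedrossian, Coti Zelati, Punshon-Smith and Weber [5] derived the flux laws predicted in [14] from two hypotheses: anomalous dissipation, and precompactness in a negative Sobolev space. Unconditional results are known for the Burgers equation [8] and for shell models [15]. There are also three-dimensional examples with specially constructed, viscosity-dependent forces [9]. The closest work is that of Bedrossian, Blumenthal and Punshon-Smith [4], who proved the cumulative Batchelor spectrum for a passive scalar (see also [20]). There the equation for the scalar is linear and the Reynolds number of the fluid is fixed.

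Let $q=\varepsilon^{-1}\operatorname{curl}\upsilon(Y)$. We fix a small $\varepsilon>0$ and let only $\nu$ tend to zero. We prove that every stationary solution of (1.1) satisfies
$$\nu\,\mathbb E\|q\|_{L^2}^2\asymp1,\qquad \mathbb E\sum_{|\xi|\le N}|\hat q(\xi)|^2\asymp\min\{\log N,\ \nu^{-1}\}$$
for large $N$, with constants independent of $\nu$ and $N$ (Theorems 5.1 and 6.1). In particular, the analogues of both hypotheses of [5] hold for (1.1). To our knowledge, this is the first proof of anomalous dissipation, together with the predicted spectrum, for a nonlinear incompressible fluid equation driven by a fixed smooth additive white noise.

We do not treat large $\varepsilon$, walls, the endpoint $\vartheta=0$ or the Newtonian case $\alpha=0$. Our lower bound on the dissipation rate is not explicit.

Since $\varepsilon$ is fixed, the fluid stores an enstrophy of order $\nu^{-1}$ at small scales. Its return to large scales would destroy any perturbative description. We exclude this by an induction over the spaces $H^{-s}$ that starts from $s=0$. We then show that the nonlinearity emits wave packets at a positive rate, that a fixed proportion of them never return, and that these are almost orthogonal.

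Several ingredients are borrowed. The correctors are perturbed test functions in the sense of [22]. Weights comparable to $|\xi|^{-2s}$ come from the theory of moment Lyapunov exponents [3], and were used to prove decay in $H^{-s}$ in [6]. The operator (3.1) is the Fourier form of Kraichnan's model (cf. [16]). Lemma 5.2 adapts the saturation method of [1], [17].

The paper is organized as follows. Section 2 fixes the setting, and Section 3 constructs the weights and correctors. The estimates uniform in $\nu$ are proved in Section 4, and anomalous dissipation in Section 5. Section 6 deals with the spectrum, the flux law and the inviscid limit.

## 2. Functional setting and notations

Let $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ carry the normalized Lebesgue measure, with $L^2$ inner product $(\cdot,\cdot)$. Set $\mathbb Z^2_*=\mathbb Z^2\setminus\{0\}$, $\xi^\perp=(-\xi_2,\xi_1)$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The space $H^\beta$ consists of the real distributions of zero mean with
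$$\|f\|_\beta^2=\sum_{\xi\ne0}|\xi|^{2\beta}|\hat f(\xi)|^2<\infty .$$
We write $H=H^0$ and $\|f\|=\|f\|_0$, and $P_N$ is the projection on the frequencies $|\xi|\le N$. On a fixed finite-dimensional space of trigonometric polynomials, the $L^2$ norm is also written $|\cdot|$. Vector fields have zero mean and zero divergence, and we put
$$[v]=\sum_j|j|\,|\hat v(j)| .$$

Let $(e_k)_{k\in\mathbb Z_*^2}$ be the real orthonormal basis of $H$ with $e_k=\sqrt2\cos(k\cdot x)$ on a half-lattice and $e_k=\sqrt2\sin(k\cdot x)$ on the opposite one. Let $\mathcal K=-\mathcal K$ be a finite subset of $\mathbb Z_*^2$, and let $\operatorname{curl}G^k=\sigma_ke_k$ with $\sigma_k=\sigma_{-k}>0$. The $W^k$ are independent Brownian motions, and $W=\sum_k\sigma_ke_kW^k$. We assume throughout that

**(H)** *$\mathcal K$ contains two non-parallel vectors of different lengths.*

Conditions of this kind are familiar from [18]. The symbol $r$ of $\mathcal R$ is even and satisfies
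$$c|\xi|^\vartheta\le r(\xi)\le C|\xi|^\vartheta\quad\text{on }\mathbb Z_*^2,\qquad 0<\vartheta<2 .$$

Put $K=\nabla^\perp\Delta^{-1}(1-\alpha\Delta)^{-1}$ and $B(f,g)=Kf\cdot\nabla g$. Then $Y=\varepsilon Kq$, and (1.1) is equivalent to
$$dq+\big(\varepsilon B(q,q)+Dq\big)dt=dW.\tag{2.1}$$
Here $D=D^0+D^\nu$ is the multiplier with symbol
$$d_\xi=\frac{r(\xi)}{1+\alpha|\xi|^2}+\frac{\nu|\xi|^2}{1+\alpha|\xi|^2}.$$
We take $0<\varepsilon\le1$ and $0\le\nu\le1$. With $a=1-\vartheta/2\in(0,1)$ and $\gamma=\nu/\alpha$, we have
$$d_\xi\asymp|\xi|^{-2a}+\nu,\qquad |d_\xi-\gamma|\le C|\xi|^{-2a}.\tag{2.2}$$

Let $\Lambda_k=|k|^2(1+\alpha|k|^2)$. For $e=\beta\cos(j\cdot x+\phi)+\cos(k\cdot x+\phi')$, a direct computation gives
$$B(e,e)=\beta\,(j^\perp\cdot k)(\Lambda_k^{-1}-\Lambda_j^{-1})\sin(j\cdot x+\phi)\sin(k\cdot x+\phi').\tag{2.3}$$

The positive constants $c,C$ depend only on $\alpha$, $r$, $\mathcal K$ and $(\sigma_k)$. Further dependence is shown by subscripts or stated. Constants never depend on $\nu$, on the exponent $s$ below, or on the choice of a stationary solution. The threshold $\varepsilon_0$ depends on the same data as $C$, and will be decreased finitely many times.

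## 3. Preliminary results

We begin with the standard well-posedness statement (cf. [10], [23]).

**Lemma 3.1.** *For $q_0\in H$, equation (2.1) has a unique adapted solution with paths in $C([0,\infty);H)$, and these solutions form a Markov family. If $\nu>0$, there is an invariant probability measure on $H$, and $\|q\|$ has finite moments of all orders under every such measure.*

**Proof.** The function $\tilde q=q-W$ solves a random equation with the a priori bound
$$\tfrac d{dt}\|\tilde q\|\le C(1+|W|^2)(1+\|\tilde q\|).$$
Galerkin's method gives an adapted solution that is locally bounded in $H$. The field $Kq$ is Lipschitz. By Friedrichs' lemma, the commutator of $Kq\cdot\nabla$ with a mollifier tends to zero boundedly and strongly in $L^2$. This yields continuity in $H$ and Itô's formula for $\|q\|^2$.

Two solutions satisfy
$$\tfrac d{dt}\|q_1-q_2\|_{-1}^2\le C(\|q_1\|+\|q_2\|)\|q_1-q_2\|_{-1}^2 .$$
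This gives uniqueness, the Markov property, and continuous dependence in $H^{-1}$ on balls of $H$. These balls are compact in $H^{-1}$. Finally, $D\ge c\nu$ gives
$$\mathbb E\|q(t)\|^{2p}\le e^{-c\nu t}\|q_0\|^{2p}+C_p\nu^{-p}.$$
The Krylov–Bogoliubov argument therefore applies, and the moment bounds follow by truncation. ∎

The Itô formulas for other quadratic forms are justified in the same way. One mollifies, writes the transport term as a commutator, and passes to the limit using Lemma 3.3 below.

The averaged action of the forced modes on frequencies will be described by the operator
$$\mathcal Am(\xi)=\sum_{k\in\mathcal K}c_k(k^\perp\cdot\xi)^2\big(m(\xi+k)+m(\xi-k)-2m(\xi)\big),\qquad c_k=\frac{\sigma_k^2}{2d_k^2\Lambda_k^2}.\tag{3.1}$$
Jumps to the origin have rate zero, so $\mathcal A$ generates a jump process on $\mathbb Z_*^2$.

**Lemma 3.2.** *There are $\nu_0>0$ and a smooth even function $\Phi\ge0$ on $\mathbb R^2$ such that*
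$$|\Phi-\log\langle\xi\rangle|\le C,\qquad|\nabla^n\Phi|\le C_n\langle\xi\rangle^{-n}\quad(n\ge1),$$
*and $\mathcal A\Phi\ge c$ on $\mathbb Z_*^2$ for all $\nu\le\nu_0$.*

**Proof.** The derivative bounds make each term of $\mathcal A\Phi$ bounded, and the $c_k$ are continuous in $\nu$. So it suffices to treat $\nu=0$.

*Step 1. Large frequencies.* Let $X_k=(k^\perp\cdot\xi)\,k\cdot\nabla_\xi$ and $\mathcal A^\circ=\sum c_kX_k^2$. On functions of the polar angle $\theta$, this operator has leading coefficient $\sum c_k(k^\perp\cdot\xi/|\xi|)^4$, which is positive by (H). By the maximum principle and the Fredholm alternative, its range has codimension one and contains no non-zero constant. Hence there are a smooth function $g(\theta)$ and a number $\lambda$ such that
$$\mathcal A^\circ\Phi_0=\lambda,\qquad\Phi_0=\log|\xi|+g(\theta).$$
By symmetrization we may take $\Phi_0$ even.

The function $\Gamma=\sum c_k(X_k\Phi_0)^2$ depends only on $\theta$. It is not identically zero, because $\Phi_0$ is unbounded on lines. The $X_k$ are divergence free, so for $F\in C_c^\infty(\mathbb R)$
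$$\lambda\int F(\Phi_0)\,d\xi=-\int F'(\Phi_0)\,\Gamma\,d\xi .$$
Since $d\xi=e^{2\Phi_0-2g}d\Phi_0\,d\theta$, we obtain $\lambda\int e^{-2g}d\theta=2\int\Gamma e^{-2g}d\theta$. Thus $\lambda>0$. By Taylor's formula, $\mathcal A\Phi_0=\lambda+O(|\xi|^{-1})$.

*Step 2. Small frequencies.* Choose $L$ so large that $\mathcal A\Phi_0\ge\lambda/2$ outside the finite set $E=\{\xi\in\mathbb Z_*^2:\Phi_0(\xi)\le L\}$. Then $\Phi_1=\max(\Phi_0,L)$ satisfies $\mathcal A\Phi_1\ge\lambda/2$ outside $E$ and $\mathcal A\Phi_1\ge0$ on $E$.

For each $\xi\neq0$, some $k\in\mathcal K$ is not parallel to $\xi$, and the jump process can follow the path $\xi+nk$, $n\ge0$. Its mean exit time $u$ from $E$ is therefore finite. It satisfies $\mathcal Au=-1$ on $E$ and $u=0$ outside $E$. For small $\delta>0$ we get $\mathcal A(\Phi_1-\delta u)\ge c$ on $\mathbb Z_*^2$.

Extend $\Phi_1-\delta u$ from the lattice to a smooth even function equal to $\Phi_0$ for large $|\xi|$, and add a constant. ∎

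Let $M_s$ be the multiplier with symbol $m_s=e^{-2s\Phi}$. Since $|\Phi(\xi\pm k)-\Phi(\xi)|\le C\langle\xi\rangle^{-1}$, we have $\mathcal Am_s=m_s(-2s\mathcal A\Phi+O(s^2))$. We fix $s_0\le\frac12\min(a,1-a)$ so small that
$$\mathcal Am_s\le-c\,s\,m_s\quad\text{on }\mathbb Z_*^2\qquad(0<s\le s_0).\tag{3.2}$$
From now on $0<s\le s_0$ and $\nu\le\nu_0$. The norms $|f|_s^2=(M_sf,f)$ satisfy
$$|f|_s\asymp\|f\|_{-s},\qquad |f|_s\le|f|_{s'}\le\|f\|\quad\text{for }s'\le s.\tag{3.3}$$
Put $\rho=a+s_0<1$. The Cauchy–Schwarz inequality and (2.2) give
$$[Kf]\le C\|f\|_{-\rho}\le C|D^{1/2}f|_s .\tag{3.4}$$
This is the estimate that requires both $\alpha>0$ and $\vartheta>0$.

We say that a family of operators $S$, depending on $s$, belongs to the class $\mathcal S$ if
$$Se^{i\xi\cdot x}=\sum_{|l|\le C}S_l(\xi)e^{i(\xi+l)\cdot x},\qquad|\nabla^nS_l(\xi)|\le C_n\langle\xi\rangle^{-2s-n}\quad(\xi\in\mathbb R^2,\ n\ge0).$$
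For instance, $M_s\in\mathcal S$. Such operators shift frequencies by a bounded amount. Hence, for functions of zero mean and $|\beta|\le1$,
$$|(Sf,g)|\le C\|f\|_{-s-\beta}\|g\|_{-s+\beta},\qquad|(Sf,Df)|\le C|D^{1/2}f|_s^2.\tag{3.5}$$

**Lemma 3.3.** *Let $S\in\mathcal S$. If the vector field $v$ is a fixed trigonometric polynomial, then $[v\cdot\nabla,S]$ and $s^{-1}[v\cdot\nabla,M_s]$ belong to $\mathcal S$. For every vector field $v$,*
$$|([v\cdot\nabla,S]f,f)|\le C[v]\,|f|_s^2,\qquad|([v\cdot\nabla,M_s]f,f)|\le Cs[v]\,|f|_s^2.\tag{3.6}$$

**Proof.** It suffices to consider $v=\hat ve^{ij\cdot x}$ with $j\neq0$ and $\hat v\cdot j=0$. Then
$$[v\cdot\nabla,S]e^{i\xi\cdot x}=i\sum_l\Big\{(\hat v\cdot l)S_l(\xi)+(\hat v\cdot\xi)\big(S_l(\xi)-S_l(\xi+j)\big)\Big\}e^{i(\xi+l+j)\cdot x}.$$
For $M_s$ only $l=0$ occurs, and every derivative of $m_s$ carries a factor $s$. This proves the first assertion.

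Let $n_-\le n_+$ be the two numbers $\langle\xi\rangle$ and $\langle\xi+j\rangle$. By the Cauchy–Schwarz inequality, (3.6) follows if the braces are bounded by $C|\hat v||j|(n_-n_+)^{-s}$, with an extra factor $s$ for $M_s$. The first term obeys this bound because $n_+\le2|j|n_-$.

For the second term, $\hat v\cdot j=0$ gives $|\hat v\cdot\xi|\le|\hat v|n_-$. If $|j|\le n_-/2$, the mean value theorem gives the bound. If $|j|>n_-/2$, then $n_+\le3|j|$, and
$$|S_l(\xi)-S_l(\xi+j)|\le Cn_-^{-2s},\qquad|m_s(\xi)-m_s(\xi+j)|\le Cs\,n_-^{-2s}\Big(1+\log\frac{n_+}{n_-}\Big).$$
Since $s\le\frac14$, we have $n_-^{1-2s}(1+\log(n_+/n_-))\le Cn_+(n_-n_+)^{-s}$, which completes the proof. ∎

Next we construct an approximate solution of (2.1). Let $\zeta=(z,y)$ solve
$$dz=-Dz\,dt+dW,\qquad\dot y=-Dy-B(z,z),\qquad\zeta(0)=0 .$$
This is a finite-dimensional diffusion, with coordinates $z_k=(z,e_k)$ for $k\in\mathcal K$ and $y_i=(y,e_i)$ for $i\in(\mathcal K+\mathcal K)\setminus\{0\}$. Let $\mathcal L$ be its generator, let $\partial_k=\partial/\partial z_k$, and put
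$$V=(1+|z|^6+|y|^2)^{10}.$$
Fix a smooth cut-off $\chi_0$ equal to 1 on $[0,1]$ and to 0 on $[4,\infty)$. Define
$$\chi=\chi_0(\varepsilon|\zeta|^2),\qquad\bar q=\chi\,(z+\varepsilon y),\qquad w=q-\bar q .$$
By Itô's formula,
$$dw+\big(\varepsilon Kq\cdot\nabla w+\varepsilon B(w,\bar q)+Dw\big)dt=F_0\,dt+\sum_kF_k\,dW^k,\qquad w(0)=q_0,\tag{3.7}$$
where $F_0=-\mathcal L\bar q-D\bar q-\varepsilon B(\bar q,\bar q)$ and $F_k=\sigma_k(e_k-\partial_k\bar q)$. These are trigonometric polynomials of bounded degree.

**Lemma 3.4.** *We have*
$$|\bar q|\le C\varepsilon^{-1/2},\qquad|F_k|\le C\ \ (k\in\mathcal K),\qquad|F_0|^2+\sum_k|F_k|^2\le C\varepsilon^4V.\tag{3.8}$$
*There is a constant $C_0$ such that, for $T\ge1$ and $p\ge2$,*
$$\Xi_T=\sup_{0\le t'\le t\le T}\int_{t'}^t(V-C_0)\quad\text{satisfies}\quad\mathbb E\,\Xi_T^p\le C_pT^{p/2}.\tag{3.9}$$

**Proof.** The first two bounds hold because $|\zeta|\le2\varepsilon^{-1/2}$ on the support of $\chi$ and $|\nabla\chi|\le C\varepsilon^{1/2}$. Where $\varepsilon|\zeta|^2<1$, we have $F_k=0$ and
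$$F_0=-\varepsilon^2\big(B(z,y)+B(y,z)\big)-\varepsilon^3B(y,y).$$
Elsewhere $|F_0|\le C\langle\zeta\rangle^3$ and $1\le\varepsilon^2|\zeta|^4$. This proves (3.8).

The function $U=1+|z|^6+|y|^2$ satisfies $\mathcal LU\le C-cU$ and $|\nabla_zU|^2\le CU^{5/3}$. Hence $\mathcal LU^n\le C_n-c_nU^n$ for all $n\ge1$. It follows that $\sup_t\mathbb EV_t^p\le C_p$ and $\mathbb E\sup_{t\le T}V_t^p\le C_pT$.

Let $\mathcal N$ be the martingale part of $V_t$. For a suitable $C_0$,
$$c\int_{t'}^t(V-C_0)\le V_{t'}+\mathcal N_t-\mathcal N_{t'} .$$
The Burkholder–Davis–Gundy inequality now gives (3.9). ∎

The last lemma of this section converts (3.2) into an estimate for the actual flow.

**Lemma 3.5.** *For $\varepsilon\le\varepsilon_0$ there are self-adjoint operators $\widetilde M=\widetilde M_s(\zeta)$, smooth in $\zeta$, with $\widetilde M(0)=M_s$ and the following properties.*

*(i) The operators $\widetilde M-M_s$ and $\partial_k\widetilde M$ are linear combinations of finitely many fixed elements of $\mathcal S$, with coefficients bounded by $Cs\varepsilon^{1/2}$. In particular,*
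$$\tfrac12|f|_s^2\le(\widetilde Mf,f)\le2|f|_s^2,\qquad(\widetilde Mf,Df)\ge c\|f\|_{-\rho}^2.\tag{3.10}$$

*(ii) If $q=\bar q+w$ and $f\in H$, then*
$$\big((\mathcal L\widetilde M+\varepsilon[Kq\cdot\nabla,\widetilde M])f,f\big)\le s\big(-c\varepsilon^2+C\varepsilon^3V+C\varepsilon\|w\|_{-\rho}\big)|f|_s^2.\tag{3.11}$$

**Proof.** The operators $A_k=Ke_k\cdot\nabla$ are skew-symmetric. We have
$$\mathcal Lz_k=-d_kz_k,\qquad\mathcal L(z_jz_k)=-(d_j+d_k)z_jz_k+\delta_{jk}\sigma_k^2 .$$
Since $B(e_k,e_k)=0$, the polynomials
$$h_i=\frac1{d_i}\Big(y_i-\sum_{j\ne k}\frac{(B(e_j,e_k),e_i)}{d_j+d_k}z_jz_k\Big)$$
satisfy $\mathcal Lh_i=-y_i$. Define $\widetilde M=M_s+\chi\,(\varepsilon M^1+\varepsilon^2M^2)$, where
$$M^1=\sum_k\frac{z_k}{d_k}[A_k,M_s],\qquad M^2=\sum_{j,k}\frac{z_jz_k}{(d_j+d_k)d_k}[A_j,[A_k,M_s]]+\sum_ih_i[A_i,M_s].$$
Assertion (i) follows from Lemma 3.3, (3.4) and (3.5).

In the region $\varepsilon|\zeta|^2<1$, the terms of order $\varepsilon$ cancel, and so do the $\zeta$-dependent terms of order $\varepsilon^2$. What remains is
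$$\begin{aligned}\mathcal L\widetilde M+\varepsilon[K\bar q\cdot\nabla,\widetilde M]={}&\varepsilon^2\sum_k\frac{\sigma_k^2}{2d_k^2}[A_k,[A_k,M_s]]\\&+\varepsilon^3[Ky\cdot\nabla,M^1]+\varepsilon^3[K\bar q\cdot\nabla,M^2].\end{aligned}\tag{3.12}$$
To compute the first term, put $E_\pm=e^{\pm ik\cdot x}k^\perp\cdot\nabla$. Since $Ke_k=\pm\Lambda_k^{-1}k^\perp e_{-k}$,
$$[A_k,[A_k,M_s]]+[A_{-k},[A_{-k},M_s]]=\Lambda_k^{-2}\big([E_+,[E_-,M_s]]+[E_-,[E_+,M_s]]\big).$$
Each double commutator on the right is the multiplier with symbol
$$(k^\perp\cdot\xi)^2\big(m_s(\xi+k)+m_s(\xi-k)-2m_s(\xi)\big).$$
So the first term on the right of (3.12) has symbol $\varepsilon^2\mathcal Am_s\le-c\varepsilon^2s\,m_s$. By Lemma 3.3, the quadratic forms of the other two terms are at most $Cs\varepsilon^3\langle\zeta\rangle^3|f|_s^2$.

In the region $\varepsilon|\zeta|^2\ge1$, the form of the left side of (3.12) is at most $Cs\langle\zeta\rangle^4|f|_s^2$. There $1\le\varepsilon^3|\zeta|^6$, so this is again bounded by $s(-c\varepsilon^2+C\varepsilon^3V)|f|_s^2$.

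Finally, (i), (3.6) and (3.4) bound the form of $\varepsilon[Kw\cdot\nabla,\widetilde M]$ by $Cs\varepsilon\|w\|_{-\rho}|f|_s^2$. ∎

## 4. Uniform estimates for stationary solutions

**Definition 4.1.** *A stationary solution is a solution of (2.1) whose initial value is independent of $W$ and is distributed according to an invariant probability measure $\mu$ on $H$.*

Stationary solutions exist for $\nu>0$ by Lemma 3.1. We do not need them to be unique in law.

**Theorem 4.2.** *Let $0<\varepsilon\le\varepsilon_0$ and $0<\nu\le\nu_0$. Every stationary solution satisfies*
$$\mathbb E\|q\|_{-s}^{2p}\le C_{p,\varepsilon}\,s^{-p}\qquad\text{for all }p\ge1,\ 0<s\le s_0.\tag{4.1}$$

The proof rests on the following lemma, which concerns a single value of $s$.

**Lemma 4.3.** *There are constants $b,C_1>0$ with the following property. Let $\varepsilon\le\varepsilon_0$ and $T=s^{-3/2}$, and let $q_0\in H$ be deterministic with $s|q_0|_s^2\le2b$. Then, for every $p\ge1$, with probability at least $1-C_{p,\varepsilon}s^p$,*
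$$s|q(T)|_s^2\le b,\qquad\sup_{t\le T}s|q(t)|_s^2\le9b,\tag{4.2}$$
$$\int_0^T\|w\|_{-\rho}^2\,dt\le C_1\varepsilon^3T,\qquad\int_0^TV\,dt\le C_1T.\tag{4.3}$$

**Proof.** By enlarging $C_{p,\varepsilon}$, we may assume that $s$ is small in terms of $\varepsilon$.

*Step 1. A differential inequality.* Let $X=(\widetilde M(\zeta)w,w)$. By (3.7) and Itô's formula,
$$dX=\Big\{\big((\mathcal L\widetilde M+\varepsilon[Kq\cdot\nabla,\widetilde M])w,w\big)-2(\widetilde Mw,Dw)+I_1+I_2\Big\}dt+d\mathcal N,$$
where
$$I_1=-2\varepsilon(\widetilde Mw,B(w,\bar q)),$$
$$I_2=2(\widetilde Mw,F_0)+\sum_k(\widetilde MF_k,F_k)+2\sum_k\sigma_k(\partial_k\widetilde M\,w,F_k),$$
$$d\mathcal N=\sum_k\big\{\sigma_k(\partial_k\widetilde M\,w,w)+2(\widetilde Mw,F_k)\big\}dW^k .$$
From (3.5) and (3.8) we obtain
$$|I_1|\le C\varepsilon\|w\|_{-1}\|B(w,\bar q)\|_1\le C\varepsilon^{1/2}\|w\|_{-\rho}^2,\qquad|I_2|\le C\varepsilon^2V^{1/2}\|w\|_{-\rho}+C\varepsilon^4V,$$
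and
$$d\langle\mathcal N\rangle\le C\big(s^2X^2+\|w\|_{-\rho}^2\big)dt.\tag{4.4}$$
We apply (3.10), (3.11) and Young's inequality. In particular, the cubic term $C\varepsilon sX\|w\|_{-\rho}$ is bounded by a small multiple of $\|w\|_{-\rho}^2$ plus $C\varepsilon^2(sX)^2$. The result is
$$dX+c\|w\|_{-\rho}^2dt\le\big\{\varepsilon^2sX(-c+CsX+C\varepsilon V)+C\varepsilon^4V\big\}dt+d\mathcal N .$$
With these constants, fix $b$ such that $4Cb\le c/2$. Let $\tau=\inf\{t:sX_t\ge4b\}\wedge T$. On $[0,\tau]$ we have
$$dX+c\|w\|_{-\rho}^2dt\le(C\varepsilon^3V-c\varepsilon^2sX)\,dt+d\mathcal N.\tag{4.5}$$

*Step 2. The fluctuations.* Put $x=s^{-7/8}$. Consider the event
$$\Xi_T\le x,\qquad|\mathcal N_t|\le x+s^{3/4}\langle\mathcal N\rangle_t\quad\text{for all }t .$$
By (3.9) and the exponential martingale inequality, its complement has probability at most $C_ps^{p/8}+2\exp(-2s^{-1/8})$ for every $p\ge2$. We work on this event. The second bound in (4.3) is then immediate.

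Let $J=\int_0^\tau\|w\|_{-\rho}^2dt$. By (4.4) and (4.5),
$$cJ\le2b/s+C\varepsilon^3T+Cx+Cs^{3/4}(T+J).$$
Since $1/s$ and $x$ are $o(T)$, we get $J\le C_1\varepsilon^3T$ for small $s$. It follows that $|\mathcal N_t|\le x+Cs^{-3/4}\le2x$ on $[0,\tau]$. Hence
$$X_t-X_{t'}\le\int_{t'}^t(C\varepsilon^3-c\varepsilon^2sX)+Cx,\qquad0\le t'\le t\le\tau.\tag{4.6}$$

*Step 3. Contraction.* If $\varepsilon_0$ is small, the integrand in (4.6) is at most $-c\varepsilon^2$ wherever $sX\ge b/8$. Let $t\le\tau$. If $sX>b/8$ on all of $[0,t]$, we take $t'=0$. Otherwise we take for $t'$ the last time in $[0,t]$ at which $sX\le b/8$. In both cases
$$sX_t\le\max\{2b-c\varepsilon^2st,\ b/8\}+Cs^{1/8}.$$
For small $s$ this forces $\tau=T$. Since $sT=s^{-1/2}$, it also gives $sX_T\le b/4$. Now (4.2) follows from $|w|_s^2\le2X$ and $|\bar q|\le C\varepsilon^{-1/2}$. ∎

**Proof of Theorem 4.2.** Let $\Theta(s)=\mu\{f:s|f|_s^2>b\}$. By (3.3), the inequality $s|f|_s^2>2b$ implies $\frac s2|f|_{s/2}^2>b$. Invariance of $\mu$ and Lemma 4.3 therefore give
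$$\Theta(s)=P\{s|q(T)|_s^2>b\}\le\Theta(s/2)+C_{p,\varepsilon}s^p .$$
Moreover $\Theta(s)\le\mu\{\|f\|^2>b/s\}$, which tends to zero with $s$. No rate is needed for this convergence. Iterating the previous inequality, we obtain
$$\Theta(s)\le C_{p,\varepsilon}s^p.\tag{4.7}$$
For $L\ge1$, (3.3) now gives $\mu\{s|f|_s^2>Lb\}\le\Theta(s/L)\le C_{p,\varepsilon}L^{-p}$. Since $p$ is arbitrary, (4.1) follows. ∎

For later use, put $s_j=2^{-j}s_0$ and
$$\mathcal G(\beta,R)=\{f\in H:\ |f|_{s_j}^2\le R+\beta/s_j\ \text{ for all }j\ge0\}.$$
By (4.7) there is $j_0$, depending on $\varepsilon$, with $\sum_{j\ge j_0}\Theta(s_j)\le\frac12$. With $R_0=b/s_{j_0}$, (3.3) yields
$$\mu(\mathcal G(b,R_0))\ge\tfrac12.\tag{4.8}$$

## 5. Anomalous dissipation

Itô's formula for $\|q\|^2$ gives the enstrophy balance of a stationary solution:
$$\mathbb E(D^0q,q)+\Pi=\eta,\qquad\Pi=\mathbb E(D^\nu q,q),\qquad\eta=\frac12\sum_k\sigma_k^2.\tag{5.1}$$
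Here $\eta$ is the injection rate, and $\Pi\asymp\nu\,\mathbb E\|q\|^2$ is the viscous dissipation rate. The following is our main result.

**Theorem 5.1.** *Assume (H), and fix $0<\varepsilon\le\varepsilon_0$. There is $c_\varepsilon>0$ such that, for every $0<\nu\le\nu_0$ and every stationary solution,*
$$\Pi\ge c_\varepsilon.\tag{5.2}$$
*If in addition $\nu\le c\varepsilon^2$, then almost surely the velocity does not belong to $H^{3+C\nu/\varepsilon^2}$.*

Hypothesis (H) cannot be dropped. If it fails, (2.3) shows that $B(z,z)=0$ on the span of the forced modes. The stationary Ornstein–Uhlenbeck process then solves (2.1), and it has $\Pi=O(\nu)$. The restriction $\vartheta<2$ is also necessary, since for $\vartheta=2$ the balance (5.1) bounds $\mathbb E\|q\|^2$.

We first show that the nonlinearity can create high modes with positive probability. For $f,g\in H$, write $f\prec_\delta g$ if
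$$\|f-g\|_{-2}\le\delta\quad\text{and}\quad|f|_s^2\le(1+\delta)|g|_s^2+\delta\quad\text{for all }s\in(0,s_0].$$
Call a trigonometric polynomial $h\in H$ *attainable* if for all $R,\delta>0$ there are $t,p_0>0$ such that
$$P\{q(t)-h\prec_\delta q_0\}\ge p_0$$
for every $\nu\le\nu_0$ and every $q_0\in H$ with $|q_0|_{s_0}\le R$. The numbers $t$ and $p_0$ may depend on $\varepsilon$. A wave vector $k$ is called attainable if all linear combinations of $e_k$ and $e_{-k}$ are.

**Lemma 5.2.** *There are attainable wave vectors of arbitrarily large length.*

**Proof.** *Step 1. Sums.* For $\delta\le1$ the following rules hold:

(a) If $f\prec_\delta g$ and $g\prec_\delta g'$, then $f\prec_{3\delta}g'$.

(b) If $\|h\|\le\delta$, then $f+h\prec_{2\delta}f$.

(c) If $f\prec_\delta g$ and $h$ is a trigonometric polynomial, then $f+h\prec_{C_h\delta}g+h$.

The first two are immediate. For (c), expand the squares and use
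$$|(M_s(f-g),h)|\le\delta\|h\|_2,\qquad|g|_s^2\le2|g+h|_s^2+2\|h\|^2 .$$
By (a), (c) and the Markov property, a sum of attainable polynomials is attainable.

*Step 2. A short-time estimate.* Let $\psi(t)$ be a path of trigonometric polynomials of bounded degree such that $\psi-W$ is $C^1$. Then $\theta=q-\psi$ solves
$$\partial_t\theta+\varepsilon K(\psi+\theta)\cdot\nabla\theta+\varepsilon B(\theta,\psi)+D\theta=f,$$
where $f=-\partial_t(\psi-W)-\varepsilon B(\psi,\psi)-D\psi$. Put $\kappa=1+|\psi|+|f|$. We use (3.4), (3.6) and the bound $\|v\cdot\nabla\theta\|_{-2}\le C[v]\|\theta\|_{-1}$. With constants depending on the degree, they give
$$\frac d{dt}|\theta|_s^2\le C(\kappa+|\theta|_{s_0})(1+|\theta|_s^2),\qquad\|\partial_t\theta\|_{-2}\le C\kappa(1+|\theta|_{s_0}^2).$$
Apply the first inequality with $s=s_0$, and then with arbitrary $s$. If $|\theta(0)|_{s_0}\le R$, and $\int_0^t\kappa$ is small in terms of $R$, $\delta$ and the degree, we conclude that
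$$\theta(t)\prec_\delta\theta(0).\tag{5.3}$$

*Step 3. The forced modes.* Let $h$ lie in the span of the forced modes, and take $\psi=W$. The event
$$\sup_{t'\le t}|W(t')-t'h/t|\le t$$
has positive probability. On it $\kappa\le C_h$, provided $t\le1$. For small $t$, (5.3), (a) and (b) show that $h$ is attainable.

*Step 4. New modes.* Suppose that all real multiples of $e$ are attainable. We claim that $h=-\varepsilon B(e,e)$ is attainable. Let $\delta$ be small and $A$ large. We proceed in three stages, restarting time and noise at each stage.

First we attain $Ae$. This leads to a state $Ae+\theta_1$ with $\theta_1\prec_\delta q_0$.

Next we wait for a time $A^{-2}$, on the event that $|W|\le1/A$ throughout this interval. Take $\psi=Ae+A^2th+W$. The terms of order $A^2$ in $f$ cancel, so $\int\kappa\le C_e/A$. For large $A$, (5.3), (a) and (b) show that the new state is $Ae+h+\theta_2$ with $\theta_2\prec_\delta\theta_1$.

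Finally we attain $-Ae$, with an accuracy chosen in terms of $A$. By (c), we arrive at $h+\theta_3$ with $\theta_3\prec_\delta\theta_2$.

Each stage has conditional probability bounded below, uniformly in $\nu$ and in $|q_0|_{s_0}\le R$. Rule (a) proves the claim.

Now let $j,k$ be attainable, non-parallel and of different lengths. In (2.3) the number $\beta$ and the two phases are arbitrary. The claim and Step 1 therefore show that $j+k$ is attainable. By (H) we can choose such $j,k\in\mathcal K$ with $|j|>|k|$ and $j\cdot k\ge0$. By induction, all the vectors $j+nk$, $n\ge0$, are attainable. ∎

The next lemma shows that a high mode, once created, escapes to infinite frequency and is hardly affected by the drag.

**Lemma 5.3.** *Let $\varepsilon\le\varepsilon_0$. There is a rate $\lambda_*=c\varepsilon^2$, and for each $R$ a constant $C_*=C_{R,\varepsilon}$, with the following property. Let $\gamma\le\lambda_*/2$, $q_0\in\mathcal G(3b/2,R)$ and $k\in\mathbb Z_*^2$, and let*
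$$\partial_t\varphi+\varepsilon Kq\cdot\nabla\varphi=0,\qquad\varphi(0)=e_k.\tag{5.4}$$
*Then, with probability at least $\frac12$, for all $t\ge0$,*
$$\|\varphi(t)\|_{-s_0}\le C_*|k|^{-s_0}e^{-\lambda_*t},\tag{5.5}$$
$$\big|e^{\gamma t}(q(t),\varphi(t))-(q_0,e_k)\big|\le C_*|k|^{-s_0}.\tag{5.6}$$

**Proof.** Lemma 4.3 applies with $s=s_j$ as soon as $s_jR\le b/2$, and its exceptional probabilities are summable in $j$. The processes $\zeta$ and $w$ do not depend on $s$. Hence there is $j_1$, depending on $R$ and $\varepsilon$, such that with probability at least $\frac56$ the bounds (4.2) and (4.3) hold for all $j\ge j_1$.

Consecutive times $T_j=s_j^{-3/2}$ have ratio less than 3. So on this event, with $T_*=T_{j_1}$, we have for all $t\geq0$
$$\|q(t)\|_{-s_0}^2\le C(t+T_*),\qquad\int_0^t\big(\varepsilon^3V+\varepsilon\|w\|_{-\rho}\big)\le C\varepsilon^{5/2}(t+T_*).\tag{5.7}$$

Let $Z=(\widetilde M_{s_0}(\zeta)\varphi,\varphi)$. By Itô's formula, (3.10) and (3.11), the process
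$$Z_t\exp\Big(c\varepsilon^2t-C\int_0^t\big(\varepsilon^3V+\varepsilon\|w\|_{-\rho}\big)\Big)$$
is a non-negative supermartingale. With probability at least $\frac56$ it never exceeds $6Z_0\le C|k|^{-2s_0}$. For small $\varepsilon_0$, this and (5.7) give (5.5).

The transport terms cancel in the differential of $(q,\varphi)$. Therefore
$$e^{\gamma t}(q(t),\varphi(t))-(q_0,e_k)=-\int_0^te^{\gamma t'}\big((D-\gamma)q,\varphi\big)dt'+\int_0^te^{\gamma t'}(\varphi,dW).$$
By (2.2) and $s_0\le a$, we have $|((D-\gamma)q,\varphi)|\le C\|q\|_{-s_0}\|\varphi\|_{-s_0}$. On the two events above, (5.5), (5.7) and $\gamma\le\lambda_*/2$ bound the first integral by $C_{R,\varepsilon}|k|^{-s_0}$.

On the same events, the stochastic integral has total quadratic variation at most $v=C_{R,\varepsilon}|k|^{-2s_0}$. Stop it when its quadratic variation reaches $v$. By Doob's inequality, the stopped integral stays below $\sqrt{6v}$ in absolute value with probability at least $\frac56$. Intersecting the three events and enlarging $C_*$ gives (5.6). ∎

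**Proof of Theorem 5.1.** The balance (5.1) gives $\mathbb E\|q\|^2\ge c$. This proves (5.2) when $\gamma>\lambda_*/2$, so we assume $\gamma\le\lambda_*/2$. The argument has three steps.

*Step 1. Packets are emitted at a positive rate.* Let $R_1=2R_0+6$, and let $C_*$ be the constant of Lemma 5.3 for $R=R_1$. By Lemma 5.2 we can fix an attainable $k$ with $C_*|k|^{-s_0}\le\frac14$.

By (4.8), for one choice of sign the set $\mathcal G(b,R_0)\cap\{\pm(f,e_k)\ge0\}$ has measure at least $\frac14$. Starting from a point $q_0$ of this set, we attain $\pm e_k$ with $\delta=\frac1{10}|k|^{-2}$. The resulting state satisfies $|(q(t),e_k)|\ge\frac12$ and
$$|q(t)|_s^2\le\tfrac54|q(t)\mp e_k|_s^2+5\le\tfrac32|q_0|_s^2+6\qquad\text{for all }s\le s_0 .$$
Since $\mu$ is invariant, we deduce
$$\mu\big(\mathcal G(3b/2,R_1)\cap\{|(f,e_k)|\ge\tfrac12\}\big)\ge2p_*,$$
where $p_*>0$ depends on $\varepsilon$ but not on $\nu$ or $\mu$.

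For each integer $i\ge0$, let $\varphi^i$ solve the transport equation in (5.4) with $\varphi^i(i)=e_k$. Let $E_i$ be the event that, for all $t\ge i$,
$$\|\varphi^i(t)\|_{-s_0}\le C_*|k|^{-s_0}e^{-\lambda_*(t-i)},\qquad|(q(t),\varphi^i(t))|\ge\tfrac14e^{-\gamma(t-i)}.\tag{5.8}$$
Stationarity, the Markov property and Lemma 5.3 give $P(E_i)\ge p_*$.

*Step 2. Almost orthogonality.* Put $T=1/\gamma$. Let $I$ be the random set of integers $i\in[0,T]$ for which $E_i$ occurs. Then $\mathbb E\,\#I\ge p_*/\gamma$.

Transport preserves inner products. Hence $\|\varphi^i(T)\|=1$, and for $i<i'$ in $I$
$$|(\varphi^i(T),\varphi^{i'}(T))|=|(\varphi^i(i'),e_k)|\le C_*e^{-\lambda_*(i'-i)} .$$
By Schur's test, the Gram matrix of $(\varphi^i(T))_{i\in I}$ has norm at most $C_\varepsilon$. Consequently
$$\frac{\#I}{16e^2}\le\sum_{i\in I}(q(T),\varphi^i(T))^2\le C_\varepsilon\|q(T)\|^2 .$$
Taking expectations gives $\gamma\,\mathbb E\|q\|^2\ge c_\varepsilon$, which proves (5.2).

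*Step 3. Almost sure roughness.* Let $\beta=2s_0\gamma/\lambda_*\le s_0$. On $E_0$, interpolation gives
$$\|\varphi^0(t)\|_{-\beta}\le\|\varphi^0(t)\|_{-s_0}^{\beta/s_0}\le e^{-2\gamma t}.$$
By (5.8), $\|q(t)\|_\beta\ge\frac14e^{\gamma t}$ on $E_0$. So with positive probability the solution leaves every ball of $H^\beta$ for good.

If $\mu$ is ergodic, Birkhoff's theorem shows that each such ball has measure zero. Thus $\mu(H^\beta)=0$. The ergodic decomposition extends this to every invariant measure. Finally, $Y\in H^{3+\beta}$ if and only if $q\in H^\beta$. ∎

## 6. Spectrum, flux law and inviscid limit

Write $\delta_hf=f(\cdot+h)-f$, and define the third order structure function
$$\Sigma(l)=\frac1{2\pi}\int_{|n|=1}\mathbb E\int_{\mathbb T^2}|\delta_{ln}q|^2\,\delta_{ln}Y\cdot n\;dx\,dn .$$

**Theorem 6.1.** *Assume (H), and fix $0<\varepsilon\le\varepsilon_0$. There are $\nu_\varepsilon,N_\varepsilon>0$ such that the following statements hold for stationary solutions with $0<\nu\le\nu_\varepsilon$.*

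*(i) For all $N\ge N_\varepsilon$,*
$$c_\varepsilon\min\{\log N,\nu^{-1}\}\le\mathbb E\|P_Nq\|^2\le C_\varepsilon\min\{\log N,\nu^{-1}\}.\tag{6.1}$$

*(ii) For $0<l\le1/N_\varepsilon$,*
$$\Big|\frac{\Sigma(l)}l+2\Pi\Big|\le C_\varepsilon\Big(l^a+\nu\log\frac1l\Big).\tag{6.2}$$

*(iii) Every sequence of stationary solutions with $\nu\to0$ has a subsequence that converges in law in $C([0,\infty);H^{-s})$ for all $s>0$. The limit is a stationary martingale solution of (2.1) with $\nu=0$. It satisfies*
$$\mathbb E(D^0q,q)\le\eta-c_\varepsilon,\qquad c_\varepsilon\log N\le\mathbb E\|P_Nq\|^2\le C_\varepsilon\log N\quad(N\ge N_\varepsilon).$$

Estimate (6.1) is the cumulative form of a $k^{-1}$ spectrum for $q$, up to wave numbers $e^{c_\varepsilon/\nu}$. Since $|\hat Y(\xi)|\asymp\varepsilon|\xi|^{-3}|\hat q(\xi)|$, it corresponds to a $k^{-7}$ spectrum for the velocity. Estimate (6.2) is Yaglom's law, with a flux that is bounded below by Theorem 5.1. Its derivation from the balance relation follows [5].

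**Proof.** Let $M$ be either $M_s$ or the operator of averaging over discs of radius $l$, and let $m$ be its symbol. We apply Itô's formula to $(Mq,q)$, use stationarity, and subtract twice (5.1). This gives
$$\varepsilon\,\mathbb E([Kq\cdot\nabla,M]q,q)+2\Pi=2\mathbb E(MD^\nu q,q)-2\mathbb E((I-M)D^0q,q)+\sum_k\sigma_k^2(1-m(k)).\tag{6.3}$$

*Step 1. The spectrum.* The upper bound follows from (4.1) with $s=1/\log N$, and from $\Pi\le\eta$.

For the lower bound take $M=M_s$. Since $0\le1-m_s\le2s\Phi$ and $s_0\le a/2$, estimate (4.1) bounds the right side of (6.3) by $C_\varepsilon(s+\nu/s)$. By (3.6), (3.4), the Cauchy–Schwarz inequality and (4.1),
$$|\mathbb E([Kq\cdot\nabla,M_s]q,q)|\le C\,\mathbb E\big(\|q\|_{-s_0}\,s|q|_s^2\big)\le C_\varepsilon\big(s\,\mathbb E|q|_s^2\big)^{1/2}.$$
Theorem 5.1 therefore provides $s_\varepsilon>0$ such that
$$s\,\mathbb E\|q\|_{-s}^2\ge c_\varepsilon\qquad\text{for }\nu/s_\varepsilon\le s\le s_\varepsilon .$$
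We take $\nu_\varepsilon\le s_\varepsilon^2$. For $N=e^{L/s}$ we have
$$\mathbb E\|q\|_{-s}^2\le\mathbb E\|P_Nq\|^2+N^{-s}\,\mathbb E\|q\|_{-s/2}^2\le\mathbb E\|P_Nq\|^2+C_\varepsilon e^{-L}/s .$$
Fix $L$ large in terms of $\varepsilon$. Then $\mathbb E\|P_Nq\|^2\ge c_\varepsilon\log N$ for $L/s_\varepsilon\le\log N\le Ls_\varepsilon/\nu$. Larger values of $N$ follow by monotonicity.

*Step 2. The flux law.* Let $M$ be convolution with the normalized indicator $\phi$ of the disc of radius $l$. Since $\operatorname{div}Y=0$,
$$([Y\cdot\nabla,M]q,q)=-\frac12\int_{\mathbb R^2}\int_{\mathbb T^2}\nabla\phi(h)\cdot\delta_hY\,|\delta_hq|^2\,dx\,dh .$$
Here $\nabla\phi$ equals $-(\pi l^2)^{-1}n$ times arc length on the circle of radius $l$. So the first term in (6.3) is $\Sigma(l)/l$.

The symbol of $M$ satisfies $|1-m(\xi)|\le C(l|\xi|)^a$ and $|m(\xi)|\le C(l|\xi|)^{-2s}$. Take $s=1/\log(1/l)$. The right side of (6.3) is then at most
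$$C\nu\,\mathbb E\|q\|_{-s}^2+Cl^a\big(1+\mathbb E\|q\|_{-a/2}^2\big)$$
in absolute value, and (4.1) gives (6.2).

*Step 3. The inviscid limit.* The bilinear map $B$ is continuous from $H^{-s_0}\times H^{-s_0}$ to $H^{-2}$. Equation (2.1) and estimate (4.1) therefore give
$$\mathbb E\|q(t)-q(t')\|_{-2}^{2p}\le C_{p,\varepsilon}|t-t'|^p\qquad\text{for }|t-t'|\le1 .$$
We interpolate this with the moment bounds in $H^{-s/4}$ and apply Kolmogorov's criterion. This bounds the paths in a Hölder space with values in $H^{-s/2}$, locally in time and uniformly in $\nu$. Hence the laws of $q$ are tight in $C([0,\infty);H^{-s})$ for every $s$.

Extract a subsequence along which $(q,W)$ converges in law. Stationarity passes to the limit, and so does the independence of the increments of $W$ from the past. The equation passes to the limit by continuity of $B$.

By (4.1), the quantities $(D^0q,q)$ and $\|P_Nq\|^2$ are uniformly integrable. The remaining assertions now follow from (5.1), (5.2) and (6.1). ∎
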